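\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathbf{1}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Av}{\mathcal{A}}
\newcommand{\Vin}{V_{\mathrm{in}}}
\newcommand{\Vout}{V_{\mathrm{out}}}
\newcommand{\step}[2]{\smallskip\noindent\textit{\underline{Step #1}. #2}.}

\begin{document}

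\title{On the Quantum Boltzmann Equation in a Trap:\\ Evaporative Cooling Forces Blow-Up}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study hard-sphere bosons in a trap of finite depth. The gas obeys the spatially inhomogeneous quantum Boltzmann equation, and a particle is lost as soon as its energy exceeds the depth. We prove that, in a harmonic or conical trap, every non-zero bounded spherically symmetric solution blows up in finite time. The datum may be arbitrarily small, and the velocity distribution need not be isotropic. The same holds for a plane-symmetric gas resting on a floor under gravity. The main tool is a new inequality which bounds the pressure of a Bose gas by its entropy dissipation, uniformly in the density.

\smallskip
\textbf{Keywords: bosons; Bose--Einstein condensation; evaporative cooling; blow-up}
\end{abstract}

\setcounter{tocdepth}{2}
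\tableofcontents

\section{Introduction}

\subsection{Problem Setup}

Let $\Phi(x)$ be a confining potential on $\R^3$, and let $\Lambda>0$ be the depth of the trap. Put
\[
H(x,v)=\tfrac12|v|^2+\Phi(x),\qquad \OO=\{(x,v):H(x,v)<\Lambda\}.
\]
The occupation number $F(t,x,v)\geq0$ of the trapped bosons solves
\begin{equation}\label{eq}
\partial_tF+v\cdot\nabla_xF-\nabla\Phi\cdot\nabla_vF=Q[F]\ \text{ in }\OO,\qquad F=0\ \text{ outside }\OO,\qquad F|_{t=0}=F_0.
\end{equation}
Here $Q$ is the hard-sphere Boltzmann--Nordheim operator \cite{Nordheim,UU},
\[
Q[f](v)=\int_{\R^3}\int_{\Sp}|\omega\cdot(v-v_*)|\Big[f'f_*'(1+f)(1+f_*)-ff_*(1+f')(1+f_*')\Big]\ud\omega\ud v_*,
\]
where $f,f_*,f',f_*'$ are the values of $f$ at $v$, $v_*$, $v'=v-(\omega\cdot(v-v_*))\omega$ and $v_*'=v+v_*-v'$. The collision integral is not truncated. A collision between two trapped particles may therefore send one of them out of $\OO$, and that particle is lost.

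We take $\Phi(x)=\phi(|x|)$, where $\phi\in C^2([0,\infty))$, $\phi(0)=0$, $\phi'>0$ on $(0,\infty)$, and $\phi(r)\to\infty$ as $r\to\infty$. The trap is called
\begin{itemize}
\item \emph{harmonic} if $\phi'(0)=0<\phi''(0)$, for example $\Phi=\frac12|x|^2$;
\item \emph{conical} if $\phi'(0)>0$, for example $\Phi=|x|$.
\end{itemize}
We call $F$ \emph{spherically symmetric} if $F(t,Ox,Ov)=F(t,x,v)$ for all $O\in SO(3)$. Such an $F$ depends on $|x|$, $|v|$ and $x\cdot v$. In particular, $F(t,x,\cdot)$ is in general not isotropic. Solutions are bounded mild solutions, as defined in Section~\ref{sec:local}.

\subsection{Background and Modelling}

Condensation is studied in the following three settings.

\smallskip
\noindent\textbf{Model 1: The closed homogeneous gas.} There is no spatial variable. Mass and energy are conserved, and they determine whether the equilibrium carries a Dirac mass.

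\smallskip
\noindent\textbf{Model 2: The closed inhomogeneous gas.} Free transport on $\mathbb{T}^3$ or $\R^3$ is added. This is the equation treated by Ouyang--Wu \cite{OW}.

\smallskip
\noindent\textbf{Model 3: The open trap.} The gas is confined by a potential of finite depth. Each escaping particle carries away more than the average energy, so the remaining gas cools. This process is called evaporative cooling \cite{Hess,KvD}, and it is how atomic condensates were first produced \cite{Anderson}. Removing the particles above the depth instantaneously is the usual kinetic description; see Luiten--Reynolds--Walraven \cite{LRW} and Holland--Williams--Cooper \cite{HWC}. That literature commonly assumes in addition that $F$ is a function of $H$.

\smallskip
This paper concerns Model 3, without the last assumption.

\subsection{Motivation and Previous Results}

At the kinetic level, the onset of Bose--Einstein condensation is signalled by the blow-up of $\|F\|_{L^\infty}$.

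For Model 1 with isotropic data, Escobedo--Vel\'azquez proved finite-time blow-up for concentrated data \cite{EV15} and for all data below the critical temperature \cite{EV14}. Condensation in finite time and its long-time behavior were studied by Lu \cite{Lu13,Lu14} and Cai--Lu \cite{CL}; see also Luo--Liu \cite{LuoLiu}. Without isotropy, Briant--Einav \cite{BE} proved local well-posedness, and Li--Lu \cite{LiLu} proved global existence for a class of high-temperature data.

For Model 2, Arkeryd--Nouri \cite{AN} studied the Cauchy problem with large data. Ouyang--Wu \cite{OW} constructed global solutions near equilibrium and near vacuum, so that no condensation occurs in these regimes. They also pointed out that the existing results on condensation were confined to homogeneous gases. A similar gap is noted in \cite{APT} for the simpler bosonic Fokker--Planck equation.

To our knowledge, the published blow-up theorems for hard-sphere bosons all concern homogeneous isotropic solutions. Our aim is a theorem for an inhomogeneous, anisotropic gas that asks nothing of the size or the temperature of the datum.

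\subsection{Main Results}

Write
\[
M_0=\iint F_0\ud x\ud v,\qquad m_0=\iint\Big(1-\frac{H}{\Lambda}\Big)F_0\ud x\ud v .
\]
Since $H<\Lambda$ in $\OO$, we have $m_0>0$ for every non-zero datum.

\subsubsection{In a Spherical Trap}

\begin{theorem}[Harmonic and Conical Traps]\label{thm:main}
Let the trap be harmonic or conical, and let $\Lambda>0$. Let $0\leq F_0\in L^\infty(\OO)$ be spherically symmetric and non-zero. Then the maximal existence time $T_*$ of the solution to \eqref{eq} is finite, and
\[
\|F(t)\|_{L^\infty}\to\infty\qquad\text{as }t\uparrow T_* .
\]
In the conical case, $T_*$ is bounded by a constant depending only on $\phi$, $\Lambda$, $M_0$ and $m_0$.
\end{theorem}

\begin{remark}
The datum may be smooth and arbitrarily small in any norm. Thus, in contrast with the free-space results of \cite{OW}, the vacuum is the only spherically symmetric global bounded solution.
\end{remark}

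\subsubsection{Under Gravity}

Now let $F$ depend on a single space variable $x\in\R$, with $v\in\R^3$ as before. Take $\Phi=g_0|x|$ with $g_0>0$, so that the transport operator is $\partial_t+v_1\partial_x-g_0\,\mathrm{sgn}(x)\partial_{v_1}$. Solutions invariant under $(x,v_1)\mapsto(-x,-v_1)$ are the same as solutions on $\{x>0\}$ with specular reflection at the floor $x=0$. Their restriction to $\{x>0\}$ need not have any symmetry in $v$.

\begin{theorem}[Gravity]\label{thm:gravity}
In this setting, every non-zero invariant datum $0\leq F_0\in L^\infty(\OO)$ leads to blow-up of $\|F(t)\|_{L^\infty}$ in finite time. The blow-up time is bounded in terms of $g_0$, $\Lambda$, $M_0$ and $m_0$.
\end{theorem}

\subsubsection{The Pressure Estimate}

For a velocity distribution $f$, let
\[
\rho=\int f\ud v,\qquad \rho u=\int fv\ud v,\qquad P=\int f|v-u|^2\ud v
\]
be its density, its momentum and three times its pressure. Let $\DD_L[f]$ be the entropy dissipation defined in \eqref{DL} below. The parameter $L$ regularizes the logarithm near $f=0$.

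\begin{theorem}[Pressure Estimate]\label{thm:pressure}
For all $R,\eps>0$ there are $L_0\geq2$ and $C_0>0$ with the following property. If $f\geq0$ is bounded and vanishes outside $B_R$, and $L\geq L_0$, then
\[
\rho P\leq\eps\rho+C_0\DD_L[f].
\]
The constants do not depend on $\rho$ or on $\|f\|_{L^\infty}$, and no symmetry of $f$ is assumed.
\end{theorem}

\begin{remark}
Our proofs use both the confinement and the instantaneous loss of particles above the depth. They do not settle whether every hard-sphere solution of Models 1 and 2 below the critical temperature blows up. Nor do we continue the solution past $T_*$ or exhibit a Dirac mass.
\end{remark}

\subsubsection{Notations}

$B_r$ is the open ball of radius $r$ centered at the origin, and $\hat c=c/|c|$. We write $v_r=v\cdot\hat x$ and $v_\perp=v-v_r\hat x$. In Sections~\ref{sec:collision} and~\ref{sec:pressure}, $C$ denotes an absolute constant. Afterwards it may also depend on the trap and on $M_0$.

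\subsection{Difficulties and Ideas}

The isotropic theory rests on monotonicity formulas for convex functions of the kinetic energy. These are not available once $F$ depends on the direction of $v$, and transport creates such a dependence immediately.

The entropy survives, but by itself it is too weak. For hard spheres, a cluster of density $m$ and width $r$ in velocity dissipates entropy at a rate of order $m^2r$. This rate vanishes as the cluster narrows. So the finiteness of the total dissipation does not exclude a cluster that keeps narrowing without ever becoming singular.

We use a mechanical obstruction instead: a trapped gas has to carry its own weight.

\begin{itemize}
\item \emph{A Bose gas that dissipates little has little pressure.} In equilibrium, the pressure of a Bose gas is bounded in terms of its temperature alone, because additional particles join the condensate. Theorem~\ref{thm:pressure} is a version of this fact far from equilibrium. If the pressure is not small, then two successive collisions populate most of a ball of velocities. Further collisions enlarge this ball until it no longer fits in $B_R$, and so some of these collisions must be dissipative. The scheme of filling and spreading goes back to the lower bounds of Carleman \cite{Carleman} and Pulvirenti--Wennberg \cite{PW}. Here we run it on level sets of $\log(1+1/f)$. The Bose factors make it uniform over all amplitudes and all small scales.

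\item \emph{The weight has to be balanced by pressure.} We express this through the multiplier $v\cdot x/|x|$ of Morawetz \cite{Morawetz}; see Lions--Perthame \cite{LP} for its use in kinetic theory. Under gravity we use an interaction functional of the type introduced by Bony \cite{Bony}; see also Cercignani \cite{Cercignani}. Such identities usually serve to bound interactions from above, whereas we use them to obtain lower bounds. This settles the conical and gravitational cases.

\item \emph{The harmonic trap needs an iteration.} Here the weight vanishes as the cloud shrinks, so the global balance only shows that the energy tends to zero. We localize the balances of entropy, momentum and energy to the ball that encloses a prescribed mass. Very little heat crosses the boundary of such a ball. An iteration in the enclosed mass, in the manner of De Giorgi \cite{DG}, then forces a positive mass to sit at the origin at a finite time.
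\end{itemize}

\subsection{Organization of the Paper}

Section~\ref{sec:collision} collects the conservation laws and a regularized $H$-theorem. Theorem~\ref{thm:pressure} is proved in Section~\ref{sec:pressure}, Theorem~\ref{thm:main} in Section~\ref{sec:trap}, and Theorem~\ref{thm:gravity} in Section~\ref{sec:gravity}.

\section{Properties of the Collision Operator}\label{sec:collision}

In this section and the next, $f\geq0$ is a bounded Borel function on $\R^3$ that vanishes outside $B_R$. We regard $Q[f]$ as a function on all of $\R^3$.

\subsection{Conservation Laws}

Let $S_c=\{a:a\cdot(c-a)=0\}$ be the sphere with diameter $[0,c]$, and let $\Av_c$ denote the average over $S_c$. Then
\begin{equation}\label{avg}
\Av_c\psi=\frac1\pi\int_{\Sp}(\omega\cdot\hat c)_+\,\psi\big((\omega\cdot c)\omega\big)\ud\omega .
\end{equation}
By Archimedes' theorem, a linear function of a uniform point $a\in S_c$ is uniformly distributed on its range. In particular, $|a|^2/|c|^2=a\cdot c/|c|^2$ is uniform on $[0,1]$.

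The measure $\mathrm{d}\sigma=\delta(a\cdot b)\ud a\ud b$ on orthogonal pairs satisfies
\begin{equation}\label{sigma}
\int G\ud\sigma=\int_{\R^3}\frac{\mathrm{d}a}{|a|}\int_{a^\perp}G(a,b)\ud b=\int_{\R^3}\pi|c|\,\Av_c\big[G(\cdot,c-\cdot)\big]\ud c .
\end{equation}
A collision is a rectangle with vertices $v$, $v+a$, $v+b$ and $v+c$, where $c=a+b$. We denote the values of a function at these four vertices by the subscripts $v,a,b,c$. With
\[
\Pi=f_vf_c(1+f_a)(1+f_b),\qquad \Pi^*=f_af_b(1+f_v)(1+f_c),
\]
formulas \eqref{avg} and \eqref{sigma} give
\[
Q[f](v)=2\int(\Pi^*-\Pi)\ud\sigma .
\]
The measure $\mathrm{d}v\ud\sigma$ is invariant under the symmetries of the rectangle.

If $\Pi$ or $\Pi^*$ is non-zero, then one diagonal has both ends in $B_R$. Hence $|c|\leq2R$, and
\begin{equation}\label{finite}
\sigma\{|a+b|\leq2R\}=16\pi^2R^4 .
\end{equation}

\begin{lemma}\label{lem:basic}
The map $f\mapsto Q[f]$ is bounded and Lipschitz in $L^\infty$ on bounded sets. We have $Q[f]\geq0$ wherever $f=0$, and $Q[f](v)=0$ for $|v|>\sqrt2R$. For every locally bounded $\varphi$,
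\begin{equation}\label{weak}
\int Q[f]\varphi\ud v=\frac12\iint(\Pi-\Pi^*)(\varphi_a+\varphi_b-\varphi_v-\varphi_c)\ud\sigma\ud v .
\end{equation}
In particular, this integral vanishes for $\varphi=1,v_i,|v|^2$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{finite}. If $f(v)=0$, then $\Pi=0$, which gives the sign. If $\Pi^*\neq0$, then $|v|^2\leq|v+a|^2+|v+b|^2\leq2R^2$, which gives the support. Formula \eqref{weak} follows from the symmetries of $\mathrm{d}v\ud\sigma$.
\end{proof}

\subsection{Entropy and the $H$-Theorem}

Put $h=\log(1+1/f)\in(0,\infty]$. Then
\begin{equation}\label{hid}
f=\frac1{\ue^h-1},\qquad 1+f=\frac1{1-\ue^{-h}},\qquad \Pi^*\ue^{h_a+h_b}=\Pi\,\ue^{h_v+h_c},
\end{equation}
the last identity holding when all four values of $h$ are finite. For $L\geq2$, let $h^L=\min(h,L)$ and define
\begin{equation}\label{DL}
X=h^L_a+h^L_b-h^L_v-h^L_c,\qquad \DD_L[f]=\iint\big[(\Pi-\Pi^*)X\big]_+\ud\sigma\ud v .
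\end{equation}
The integral includes the collisions that send a particle out of the support of $f$.

Without the truncation at $L$, the product $(\Pi-\Pi^*)X$ would be non-negative. The next lemma shows that the truncation causes an error that is only linear in $f$.

\begin{lemma}[$H$-Theorem]\label{lem:H}
We have
\[
\int_{\R^3}Q[f]\,h^L\ud v\geq\frac12\DD_L[f]-CR^4\ue^{-L}\rho .
\]
\end{lemma}

\begin{proof}
Let $\eta=\ue^{-L}$, $y=f/(1+f)$ and $\bar y=\max(y,\eta)=\ue^{-h^L}$. Let $N$ be the product of the four factors $1+f$. Then
\[
\Pi=Ny_vy_c,\qquad \Pi^*=Ny_ay_b,\qquad X=\log\frac{\bar y_v\bar y_c}{\bar y_a\bar y_b}.
\]
Suppose that $(\Pi-\Pi^*)X<0$. After relabelling the vertices, we may assume that $\Pi>\Pi^*$, $X<0$, $y_a\leq y_b$ and $y_v\leq y_c$. Then
\[
\bar y_a\bar y_b>\bar y_v\bar y_c\geq y_vy_c>y_ay_b .
\]
Hence $y_a<\eta$, so $\bar y_a=\eta$, and $y_v^2<\eta$. Since $L\geq2$, both $1+f_a$ and $1+f_v$ are at most $2$.

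Using $s\log(t/s)\leq t-s$ and $\bar y_v\geq\eta$, we obtain
\[
|(\Pi-\Pi^*)X|\leq N(\eta\bar y_b-\bar y_v\bar y_c)\leq N\eta(\bar y_b-\bar y_c).
\]
In particular $\bar y_b>\bar y_c\geq\eta$, so $\bar y_b=y_b$. The right-hand side is therefore at most
\[
N\eta(y_b-y_c)=\eta(1+f_v)(1+f_a)(f_b-f_c)\leq4\eta f_b .
\]
Thus, in all cases, the negative part of $(\Pi-\Pi^*)X$ is at most $4\eta(f_v+f_a+f_b+f_c)\id_{|c|\leq2R}$. We conclude by \eqref{finite} and \eqref{weak}.
\end{proof}

\section{The Pressure Estimate}\label{sec:pressure}

Fix a velocity $v$ with $f(v)>0$, and translate it to the origin. Then $f$ vanishes outside some ball of radius $R$ that contains $0$. We work with the rectangles that have a vertex at $0$. Put
\[
D=\frac1{f(0)}\int\big[(\Pi-\Pi^*)X\big]_+\ud\sigma,\qquad g=\min\big(f,f(0)\big),\qquad k=\max\big(h,h(0)\big).
\]
Then $g=1/(\ue^k-1)\leq1/k$. We also write
\[
\beta(r,\lambda)=\frac{|\{c\in B_r:h(c)>\lambda\}|}{|B_r|}
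\]
for the fraction of $B_r$ on which $f$ lies below the level $1/(\ue^\lambda-1)$.

\subsection{Dissipative Collisions}

We single out two families of rectangles on which $h$ is far from additive:
\begin{align*}
\Vin&=\{(a,b):k(a+b)\leq L/3,\ k(a)>3k(a+b)\},\\
\Vout(\lambda)&=\{(a,b):h(a)\leq\lambda,\ h(b)\leq\lambda,\ h(a+b)>3\lambda\}.
\end{align*}

\begin{lemma}\label{lem:cost}
For $0<\lambda\leq L/3$, we have
\[
\int_{\Vin}g(a+b)\ud\sigma\leq6D,\qquad \sigma\big(\Vout(\lambda)\big)\leq6\lambda\ue^{2\lambda}D .
\]
\end{lemma}

\begin{proof}
We use \eqref{hid}, the inequality $1-\ue^{-s/3}\geq(1-\ue^{-s})/3$, and $L\geq2$. Treating the cases $h\leq L$ and $h>L$ separately, we find
\begin{equation}\label{elem}
(1+f)\big(1-\ue^{-h^L/3}\big)\geq\tfrac16,\qquad (1+f)h^L\geq1 .
\end{equation}

On $\Vin$ we have $h_v,h_c\leq k(c)\leq L/3$ and $h_a^L\geq3k(c)$. Hence $X\geq h^L_a/3+h^L_b$ and $\Pi^*\leq\ue^{-X}\Pi$. By \eqref{elem},
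\[
(\Pi-\Pi^*)X\geq f_vf_c\,(1+f_a)\big(1-\ue^{-h^L_a/3}\big)\,(1+f_b)h^L_b\geq\tfrac16f(0)g(c).
\]

On $\Vout(\lambda)$ we have $-X\geq h_c^L/3\geq\lambda$ and $\Pi\leq\ue^X\Pi^*$. Hence
\[
(\Pi-\Pi^*)X\geq f_af_b(1+f_v)\,(1+f_c)\big(1-\ue^{-h_c^L/3}\big)\,\lambda\geq\frac{f(0)\,\lambda}{6(\ue^\lambda-1)^2}\geq\frac{f(0)}{6\lambda\ue^{2\lambda}} .
\]
Integrating these two bounds gives the result.
\end{proof}

\subsection{Filling a Ball}

However the mass in a shell is distributed, it populates most of a smaller ball unless $D$ is large.

\begin{lemma}\label{lem:fill}
Let $r>0$, and suppose that $m=\int_{r\leq|c|<2r}g\ud c$ is positive. Put $\lambda=60r^3/m$, and assume $9\lambda\leq L$. Then, for $0<\kappa<\frac12$,
\[
\beta(\kappa r,9\lambda)\leq2\kappa+C\kappa^{-6}\ue^{2\lambda}\frac{D}{rm}.
\]
\end{lemma}

\begin{proof}
The shell has volume less than $30r^3$, and $g\leq1/k$. Hence the set
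\[
A=\{r\leq|c|<2r:\ k(c)\leq\lambda\}
\]
satisfies $\int_Ag\geq m/2$.

Define a finite measure $\mathbb P$ on triples $(c,a,y)$ as follows. The point $c$ has density $g\id_A$. Given $c$, the point $a$ is uniform on $S_c$. Given $a$, the point $y$ is uniform on $S_a$. Note that $|y|\leq|a|\leq|c|$. We bound $\mathbb P(y\in G)$ from both sides, where
\[
G=\{y:\kappa^2r\leq|y|<\kappa r,\ h(y)>9\lambda\}.
\]

\step{1}{Lower bound} Fix $c$. For each $\omega\in\Sp$, the quantity $s=\omega\cdot a$ is uniform on the interval with endpoints $\frac12(\omega\cdot c\pm|c|)$, which has length $|c|$. By \eqref{avg} and $|a|\leq|c|$, the conditional mean of a function $\psi(y)\geq0$ is at least
\[
\frac1{\pi|c|^2}\int_{\Sp}\int_0^{(\omega\cdot c+|c|)/2}s\,\psi(s\omega)\ud s\ud\omega=\frac1{\pi|c|^2}\int_{\{2|y|<|c|+\hat y\cdot c\}}\frac{\psi(y)}{|y|}\ud y .
\]
The last domain contains every non-zero $y\in B_{\kappa r}$ with $1+\hat y\cdot\hat c\geq2\kappa$. It therefore omits at most a fraction $\kappa$ of $B_{\kappa r}$. Consequently
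\begin{equation}\label{lower}
\mathbb P(y\in G)\geq\frac m2\cdot\frac{|G|-\kappa|B_{\kappa r}|}{4\pi\kappa r^3}.
\end{equation}

\step{2}{Upper bound} If $y\in G$, then $k(y)>9k(c)$ and $|a|\geq\kappa^2r$. So one of the following holds:
\begin{itemize}
\item[(I)] $k(a)>3k(c)$, and then $(a,c-a)\in\Vin$;
\item[(II)] $k(a)\leq3k(c)$ and $k(y)>3k(a)$, and then $(y,a-y)\in\Vin$ because $3\lambda\leq L/3$.
\end{itemize}
By \eqref{sigma} and Lemma~\ref{lem:cost}, case (I) has measure at most $6D/(\pi r)$.

In case (II),
\[
\frac{g(c)}{g(a)}\leq\frac{\ue^{3k(c)}-1}{\ue^{k(c)}-1}\leq3\ue^{2\lambda}.
\]
Let $q(a)$ be the fraction of points $y\in S_a$ with $(y,a-y)\in\Vin$. Then $\int\pi|a|g(a)q(a)\ud a\leq6D$ by Lemma~\ref{lem:cost}. Using both forms of \eqref{sigma}, we bound the measure of case (II) by
\[
\frac{3\ue^{2\lambda}}{\pi r}\int\id_{|b|\leq2r}\,\id_{|a|\geq\kappa^2r}\,g(a)q(a)\ud\sigma(a,b)
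=12\ue^{2\lambda}\int_{|a|\geq\kappa^2r}\frac r{|a|}g(a)q(a)\ud a\leq\frac{72\ue^{2\lambda}D}{\pi\kappa^4r}.
\]

Comparing with \eqref{lower}, we get $|G|/|B_{\kappa r}|\leq\kappa+C\kappa^{-6}\ue^{2\lambda}D/(rm)$. The ball $B_{\kappa^2r}$ adds a fraction at most $\kappa^3$.
\end{proof}

\subsection{Spreading}

The next lemma will be applied an unbounded number of times. It is therefore essential that it does not amplify a small exceptional set.

\begin{lemma}\label{lem:spread}
There is an absolute constant $C_1$ such that, for $r>0$ and $0<\lambda\leq L/3$,
\[
\beta(3^{1/4}r,3\lambda)\leq\frac12\beta(r,\lambda)+C_1\beta(r,\lambda)^{7/6}+C_1\frac{\lambda\ue^{2\lambda}}{r^4}D .
\]
\end{lemma}

\begin{proof}
Let $r'=3^{1/4}r$, $\beta=\beta(r,\lambda)$, $G=\{c\in B_r:h(c)>\lambda\}$ and $q(c)=\Av_c\id_G$. We divide the points $c\in B_{r'}$ with $h(c)>3\lambda$ into three classes.

\step{1}{Points with $|c|<r$} These lie in $G$. They occupy a fraction at most $3^{-3/4}\beta\leq\beta/2$ of $B_{r'}$.

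\step{2}{Points with $|c|\geq r$ and $q(c)\leq1/20$} The fraction of points $a\in S_c$ with $|a|<r$ and $|c-a|<r$ is
\[
\frac{2r^2}{|c|^2}-1\geq\frac2{\sqrt3}-1>\frac3{20}.
\]
Removing those with $a\in G$ or $c-a\in G$ leaves a fraction at least $1/20$. For the remaining points, $(a,c-a)\in\Vout(\lambda)$. By \eqref{sigma} and Lemma~\ref{lem:cost}, this class has volume at most $C\lambda\ue^{2\lambda}D/r$.

\step{3}{Points with $|c|\geq r$ and $q(c)>1/20$} We claim that
\begin{equation}\label{L2}
\int_{B_{r'}}\big(\pi|c|q(c)\big)^2\ud c\leq2r'\iint_{G\times G}\frac{\mathrm{d}a\ud a'}{|a\times a'|}.
\end{equation}
Indeed, for continuous compactly supported $\psi\geq0$,
\[
\pi|c|\,\Av_c\psi=\lim_{s\downarrow0}\frac1{2s}\int\psi(a)\id_{\{|a\cdot c-|a|^2|<s\}}\ud a .
\]
In the variable $c$, the two slabs corresponding to $a$ and $a'$ meet within $B_{r'}$ in a set of volume at most $(2s)^2\,2r'/|a\times a'|$. Fatou's lemma gives the analogue of \eqref{L2} for $\psi$. It extends to indicators of open sets by monotone convergence, and then to $\id_G$ by outer regularity.

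Take $r=1$ for the moment. Let $d(a')$ be the distance from $a'$ to the line $\R a$. For every $s>0$,
\[
\int_G\frac{\mathrm{d}a'}{d(a')}\leq\frac{|G|}s+4\pi s,
\]
so this integral is at most $C|G|^{1/2}$. Also $|a\times a'|=|a|\,d(a')$ and $\int_G|a|^{-1}\ud a\leq C|G|^{2/3}$. After rescaling, the right-hand side of \eqref{L2} is at most $Cr^5\beta^{7/6}$. By Chebyshev's inequality, the third class has volume at most $Cr^3\beta^{7/6}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pressure}}

\step{1}{One shell} Let $\eps'>0$. We show that there are $L_0$ and $C'$, depending only on $R$ and $\eps'$, such that for $L\geq L_0$ and $0<r\leq R$,
\begin{equation}\label{shell}
r\int_{r\leq|c|<2r}g\ud c\leq\eps'+C'D .
\end{equation}
Fix $\beta_*\in(0,\frac12)$ with $C_1\beta_*^{1/6}\leq\frac14$, and put
\[
\kappa=\frac{\beta_*}4,\qquad \lambda_*=\frac{540(3R)^4}{\kappa^4\eps'},\qquad L_0=\max(2,3\lambda_*).
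\]
Let $m$ be the integral in \eqref{shell}. We may assume $rm>\eps'$. With $\lambda=60r^3/m$, define
\[
r_j=3^{j/4}\kappa r,\qquad \lambda_j=3^{j+2}\lambda,\qquad \beta_j=\beta(r_j,\lambda_j).
\]
The ratio $\lambda_j/r_j^4=540\kappa^{-4}/(rm)$ does not depend on $j$.

Let $J$ be the first index with $r_J\geq2R$. Then $r_J\leq3R$, and hence $\lambda_j\leq\lambda_*\leq L/3$ for all $j\leq J$. Put $\xi=\ue^{2\lambda_*}D/(rm)$. Lemmas~\ref{lem:fill} and~\ref{lem:spread} give an absolute constant $C_2$, independent of $j$, such that
\[
\beta_0\leq\tfrac12\beta_*+C_2\xi,\qquad \beta_{j+1}\leq\tfrac34\beta_*+C_2\xi\quad\text{whenever }j<J\text{ and }\beta_j\leq\beta_* .
\]
If $C_2\xi\leq\beta_*/4$, then by induction $\beta_J\leq\beta_*<\frac12$. However, $h=\infty$ outside a ball of radius $R$, so $\beta_J\geq\frac78$. Therefore $C_2\xi>\beta_*/4$, that is, $rm\leq4C_2\beta_*^{-1}\ue^{2\lambda_*}D$. This proves \eqref{shell}.

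\step{2}{Summation} The function $g$ vanishes for $|c|\geq2R$. Summing \eqref{shell} over $r=2^{-j}R$, $j\geq0$, gives
\[
\int g(c)|c|^2\ud c\leq8R(\eps'+C'D).
\]
We now undo the translation and write $D=D(v)$. By definition, $\int fD\ud v\leq\DD_L[f]$. Hence
\[
\rho P=\frac12\iint ff_*|v-v_*|^2\leq\int f(v)\int\min(f,f_*)|v-v_*|^2\ud v_*\ud v\leq8R\big(\eps'\rho+C'\DD_L[f]\big).
\]
Taking $\eps'=\eps/(8R)$ completes the proof.\qed

\begin{corollary}\label{cor:P}
There are $L_1$ and $C_R$, depending only on $R$, such that for $L\geq L_1$,
\[
P\leq2+C_R\sqrt{\DD_L[f]}.
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:pressure} with $\eps=1$. If $P\geq2$, it gives $\rho P\leq2C_0\DD_L[f]$. Since $P\leq R^2\rho$, we have $P^2\leq R^2\rho P$.
\end{proof}

\section{Blow-Up in a Spherical Trap}\label{sec:trap}

From now on $R=\sqrt{2\Lambda}$, so that $F(t,x,\cdot)$ vanishes outside $B_R$. The quantities $\rho,u,P,\DD_L$ are those of $F(t,x,\cdot)$.

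\subsection{Local Solutions}\label{sec:local}

Let $\Psi_t$ be the Hamiltonian flow of $H$. Trajectories with $x\times v\neq0$ stay away from $x=0$. Thus $\Psi_t$ is defined almost everywhere in $\OO$ for all times, and it preserves $\OO$ and the Lebesgue measure.

A \emph{solution} on $[0,T]$ is a bounded measurable function $F\geq0$, vanishing outside $\OO$, such that for almost every $z\in\OO$ and all $t\in[0,T]$,
\[
F(t,\Psi_tz)=F_0(z)+\int_0^tQ[F](s,\Psi_sz)\ud s .
\]

\begin{lemma}[Local Well-Posedness]\label{lem:local}
For $0\leq F_0\in L^\infty(\OO)$ there is a unique maximal solution, defined on some interval $[0,T_*)$. If $T_*<\infty$, then $\|F(t)\|_{L^\infty}\to\infty$ as $t\uparrow T_*$. Spherical symmetry is preserved.
\end{lemma}

\begin{proof}
Let $K=2\|F_0\|_{L^\infty}+1$. By \eqref{finite}, there is $\Gamma=\Gamma(K)$ such that $Q[F]+\Gamma F\geq0$ whenever $0\leq F\leq K$. Define $\tilde F$ on $\OO$ by
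\[
\tilde F(t,\Psi_tz)=\ue^{-\Gamma t}F_0(z)+\int_0^t\ue^{-\Gamma(t-s)}\big(Q[F]+\Gamma F\big)(s,\Psi_sz)\ud s .
\]
By Lemma~\ref{lem:basic}, the map $F\mapsto\tilde F$ is a contraction of the set $\{0\leq F\leq K\}$ in $L^\infty((0,T)\times\OO)$, for a time $T$ depending only on $K$. This gives existence and the blow-up criterion. Uniqueness follows from the Lipschitz bound on $Q$, and it implies the preservation of symmetry.
\end{proof}

\subsection{Balance Laws}

Let $\TT=\partial_t+v\cdot\nabla_x-\nabla\Phi\cdot\nabla_v$. Define the \emph{evaporation density}
\[
\EE=Q[F]\,\id_{\{H\geq\Lambda\}} .
\]
By Lemma~\ref{lem:basic}, $\EE$ is non-negative and supported in $\{\Phi<\Lambda,\ |v|\leq\sqrt2R\}$.

Each of the functions $\psi=1,\ |x|,\ v_r,\ x\cdot v,\ H$ is a collision invariant for fixed $x$. Therefore, for every Lipschitz function $\zeta(t,x)$,
\begin{equation}\label{balance}
\ddt\iint\zeta F\psi=\iint F\big(\zeta\,\TT\psi+\psi\,\TT\zeta\big)-\iint\zeta\EE\psi ,
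\end{equation}
where
\[
\TT|x|=v_r,\qquad \TT v_r=\frac{|v_\perp|^2}{|x|}-\phi',\qquad \TT(x\cdot v)=|v|^2-|x|\phi',\qquad \TT H=0 .
\]
For smooth $\zeta$, this follows by differentiating along trajectories, since $1/|x|$ is integrable on $\OO$. The Lipschitz case follows by mollification.

Next, let
\[
s_L(z)=\int_0^z\min\big(\log(1+1/s),L\big)\ud s .
\]
Then $0\leq s_L(z)\leq2\sqrt z$, because $\log(1+1/s)\leq s^{-1/2}$. Outside $\OO$ we have $h^L=L$. Hence Lemma~\ref{lem:H} gives, for Lipschitz $\zeta\geq0$,
\begin{equation}\label{entropy}
\ddt\iint\zeta s_L(F)\geq\iint s_L(F)\,\TT\zeta+\int\zeta\Big(\frac12\DD_L-C\ue^{-L}\rho\Big)\ud x-L\iint\zeta\EE .
\end{equation}

Write $M(t)=\iint F$ and $E(t)=\iint FH$.

\begin{lemma}\label{lem:budget}
The energy $E$ is non-increasing, and
\begin{equation}\label{evap}
m_0\leq M(t)\leq M_0,\qquad \int_t^{T_*}\iint\EE\leq\frac{E(t)}\Lambda\leq M_0 .
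\end{equation}
Moreover, for every $\eps>0$ there is $C_\eps$ such that, whenever $0\leq t<t+T<T_*$,
\begin{equation}\label{rhoP}
\int_t^{t+T}\int\rho P\ud x\ud s\leq\eps T+C_\eps .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{balance} with $\zeta=1$, we have $M'=-\iint\EE$ and $E'\leq-\Lambda\iint\EE$. This gives \eqref{evap}, since $m_0=M_0-E(0)/\Lambda$.

By \eqref{entropy} with $\zeta=1$,
\[
\frac12\int_t^{t+T}\int\DD_L\leq2\sqrt{|\OO|M_0}+LM_0+C\ue^{-L}M_0T .
\]
Apply Theorem~\ref{thm:pressure} with $\eps/(2M_0)$ in place of $\eps$. Its constant $C_0$ does not depend on $L$, so we may choose $L\geq L_0$ with $2C_0C\ue^{-L}M_0\leq\eps/2$. This yields \eqref{rhoP}.
\end{proof}

For the rest of this section, $F$ is spherically symmetric and non-zero. Then $u=u_r\hat x$, and therefore
\begin{equation}\label{perp}
\int F|v_\perp|^2\ud v\leq P .
\end{equation}

\begin{lemma}[Weight Balance]\label{lem:weight}
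For every $\eps>0$ there is $C_\eps$ such that, for $0<T<T_*$,
\[
\frac1T\int_0^T\iint F\phi'\leq\eps+\frac{C_\eps}T .
\]
\end{lemma}

\begin{proof}
Take $\zeta=1$ and $\psi=v_r$ in \eqref{balance}. By \eqref{evap} and \eqref{perp},
\[
\int_0^T\iint F\phi'\leq C+\int_0^T\int\frac P{|x|}.
\]
The function $|x|^{-2}$ is locally integrable in $\R^3$, and $P^2\leq R^2\rho P$. By the Cauchy--Schwarz inequality and \eqref{rhoP}, the last integral is at most
\[
C\sqrt{T(\eps T+C_\eps)}\leq2C\sqrt\eps\,T+C_\eps' .
\]
It remains to rename $\eps$.
\end{proof}

\subsection{The Conical Trap}

\begin{proof}[Proof of Theorem~\ref{thm:main} in the conical case]
We have $\phi'\geq g_0>0$ on $\{\Phi\leq\Lambda\}$. By \eqref{evap} and Lemma~\ref{lem:weight},
\[
g_0m_0\leq\eps+C_\eps/T\qquad\text{for all }T<T_* .
\]
Taking $\eps=g_0m_0/2$ gives $T_*\leq2C_\eps/(g_0m_0)$. The blow-up follows from Lemma~\ref{lem:local}.
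\end{proof}

\subsection{The Harmonic Trap}

In the harmonic case there is $\gamma>0$ such that, on $\{\Phi\leq\Lambda\}$,
\begin{equation}\label{harm}
\gamma^2r\leq\phi'(r)\leq Cr,\qquad \tfrac12\gamma^2r^2\leq\phi(r)\leq Cr^2 .
\end{equation}
Put $\tau=\pi/\gamma$. Throughout this subsection we assume, for contradiction, that $T_*=\infty$.

\subsubsection{Decay of the Energy}

\begin{lemma}\label{lem:decay}
We have $E(t)\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{balance} with $\zeta=1$ and $\psi=x\cdot v$, and by \eqref{evap},
\[
\int_0^T\iint F|v|^2\leq C+\int_0^T\iint F|x|\phi' .
\]
Both $|x|\phi'$ and $\phi$ are at most $C\phi'$ in the trap. Hence Lemma~\ref{lem:weight} gives $\frac1T\int_0^TE\to0$. Since $E$ is non-increasing, the claim follows.
\end{proof}

\subsubsection{Localization in the Enclosed Mass}

Define the enclosed mass and the enclosed evaporation rate by
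\[
\MM(t,x)=\int_{|y|\leq|x|}\rho(t,y)\ud y,\qquad n(t,x)=\int_{|y|\leq|x|}\int\EE(t,y,v)\ud v\ud y .
\]
Taking $\psi=1$ and radial $\zeta$ in \eqref{balance} shows that $\partial_t\MM=-4\pi|x|^2\rho u_r-n$. Since $F$ is bounded on finite time intervals, $\MM$ is locally Lipschitz in $(t,x)$.

If $\chi$ is a non-increasing $C^1$ function and $\zeta=\chi(\MM)$, then
\begin{equation}\label{Tzeta}
\TT\zeta=|\chi'(\MM)|\,\Big[n-4\pi|x|^2\rho\,(v_r-u_r)\Big].
\end{equation}
The advantage of this cutoff is that only the relative velocity $v_r-u_r$ appears. We have
\begin{equation}\label{moments}
\int F(v_r-u_r)\ud v=0,\qquad 0\leq\int F(v_r-u_r)v_r\ud v\leq P,\qquad \Big|\int F(v_r-u_r)H\ud v\Big|\leq RP .
\end{equation}
For the last bound, use the first identity to replace $H$ by $\frac12(|v|^2-|u|^2)$, whose modulus is at most $R|v-u|$.

For $0<\mu\leq m_0$, let $\BB_\mu(t)=\{x:\MM(t,x)<\mu\}$. By \eqref{evap}, this is a ball containing mass exactly $\mu$. Set
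\[
n_\mu(t)=\int_{\BB_\mu(t)}\int\EE\ud v\ud x,\qquad
U(\mu,t_0)=\sup_{t\geq t_0}\bigg[\int_{\BB_\mu(t)}\int FH\ud v\ud x+\int_t^{t+\tau}n_\mu(s)\ud s\bigg].
\]
Note that $n\leq n_\mu$ on $\BB_\mu$. Also $U(\mu,t_0)>0$, because $H>0$ almost everywhere.

\begin{lemma}\label{lem:iter}
There are constants $C$ and $N$ with the following property. Let $0<\delta\leq\min(1,\tau)$, $4\delta<\mu\leq m_0$ and $t_0\geq0$. If $U=U(\mu,t_0)\leq1$, then
\[
U(\mu-4\delta,t_0+\delta)\leq C\delta^{-N}U^{9/8}.
\]
\end{lemma}

\begin{proof}
In this proof, $A\lesssim B$ means $A\leq C\delta^{-N}B$ for some $C,N$ independent of $\mu,\delta,t_0$. All times are at least $t_0$. On each time interval of length at most $2\tau$, the definition of $U$ and \eqref{rhoP} give
\begin{equation}\label{window}
\int n_\mu\ud s\leq2U,\qquad \iint\rho P\ud x\ud s\leq C .
\end{equation}

\step{1}{Radius} If $x\in\BB_{\mu-\delta}(t)$, then $\BB_\mu(t)\setminus B_{|x|}$ contains mass at least $\delta$. Hence $\delta\phi(|x|)\leq U$. By \eqref{harm},
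\[
\BB_{\mu-\delta}(t)\subset B_\ell\quad\text{for all }t\geq t_0,\qquad\text{with }\ell\lesssim U^{1/2}.
\]
Choose $\chi$ equal to $1$ on $[0,\mu-2\delta]$ and to $0$ on $[\mu-\delta,\infty)$, with $-2/\delta\leq\chi'\leq0$. Put $\zeta=\chi(\MM)$. Both $\zeta$ and $\chi'(\MM)$ vanish outside $\BB_{\mu-\delta}$.

\step{2}{Dissipation} Since $s_L(F)\leq2\sqrt F$, the Cauchy--Schwarz inequality gives
\[
\iint\zeta s_L(F)\leq C\ell^{3/2},\qquad \int s_L(F)\,|v_r-u_r|\ud v\leq C\sqrt P .
\]
Integrate \eqref{entropy} over $[t,t+\tau]$. The contribution of $n$ in \eqref{Tzeta} is non-negative and may be dropped. We obtain
\[
\int_t^{t+\tau}\!\!\int\zeta\DD_L\lesssim\ell^{3/2}+\ell^2\int_t^{t+\tau}\!\!\int\rho\sqrt P+\ue^{-L}+LU .
\]
The integral on the right is bounded, by \eqref{window} and $\sqrt P\leq1+P$. Choose $L=L_1+\log(1/U)$, with $L_1$ from Corollary~\ref{cor:P}. Then
\[
\int_t^{t+\tau}\!\!\int\zeta\DD_L\lesssim U^{3/4}.
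\]
Define $A(s)=\int\zeta P/|x|\ud x$. Corollary~\ref{cor:P} and the Cauchy--Schwarz inequality yield
\begin{equation}\label{A}
\int_t^{t+\tau}A\ud s\leq C\ell^2+C\Big(\ell\int_t^{t+\tau}\!\!\int\zeta\DD_L\Big)^{1/2}\lesssim U^{5/8}.
\end{equation}

\step{3}{A smaller radius} Let $Y=\iint\zeta F|x|$ and $I=\iint\zeta Fv_r$. We use \eqref{balance}, together with \eqref{perp}, \eqref{harm}, \eqref{Tzeta} and \eqref{moments}. The pressure flux through the cutoff vanishes in the equation for $Y$, and it is non-positive in the equation for $I$. Hence
\[
Y'=I+e_1,\qquad I'\leq-\gamma^2Y+A+e_2,\qquad |e_1|+|e_2|\lesssim n_\mu .
\]
For $s\in[t,t+\tau]$, put
\[
Z(s)=\gamma Y(s)\cos\big(\gamma(s-t)\big)-I(s)\sin\big(\gamma(s-t)\big).
\]
The sine is non-negative on this interval, so $Z'\geq-A-\gamma|e_1|-|e_2|$. Moreover $Z(t)=\gamma Y(t)$ and $Z(t+\tau)=-\gamma Y(t+\tau)\leq0$. By \eqref{window} and \eqref{A},
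\[
Y(t)\lesssim U^{5/8}\qquad\text{for every }t\geq t_0 .
\]
If $x\in\BB_{\mu-3\delta}(t)$, then $\BB_{\mu-2\delta}(t)\setminus B_{|x|}$ contains mass at least $\delta$, and $\zeta=1$ there. Hence $\delta|x|\leq Y(t)$, and
\[
\BB_{\mu-3\delta}(t)\subset B_{\tilde\ell}\quad\text{for all }t\geq t_0,\qquad\text{with }\tilde\ell\lesssim U^{5/8}.
\]

\step{4}{Energy on average} Choose $\tilde\chi$ equal to $1$ on $[0,\mu-4\delta]$ and to $0$ on $[\mu-3\delta,\infty)$, with $-2/\delta\leq\tilde\chi'\leq0$. Put
\[
\tilde\zeta=\tilde\chi(\MM),\qquad W=\iint\tilde\zeta FH,\qquad V=\iint\tilde\zeta F\,x\cdot v .
\]
By the definition of $U$, we have $|V|\leq\tilde\ell\sqrt{2M_0U}$. From \eqref{balance}, \eqref{harm}, \eqref{Tzeta} and \eqref{moments},
\[
\Big|V'-\iint\tilde\zeta F|v|^2\Big|\lesssim\tilde\ell^2+\tilde\ell^3\int\rho P\ud x+\tilde\ell\,n_\mu .
\]
The potential part of $W$ is at most $C\tilde\ell^2$. Integrating and using \eqref{window}, we get
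\begin{equation}\label{Wavg}
\int_t^{t+\delta}W\ud s\lesssim\tilde\ell U^{1/2}+\tilde\ell^2+\tilde\ell^3+\tilde\ell U\lesssim U^{9/8}.
\end{equation}

\step{5}{Energy at all times} Take $\psi=H$ in \eqref{balance}. Recall that $H\geq\Lambda$ on the support of $\EE$, and that the energy in $\BB_\mu$ is at most $U$. By \eqref{Tzeta} and \eqref{moments},
\[
W'+\Lambda\iint\tilde\zeta\EE\lesssim\tilde\ell^2\int\rho P\ud x+Un_\mu .
\]
Let $t\geq t_0+\delta$. By \eqref{Wavg}, there is $s\in[t-\delta,t]$ with $W(s)\lesssim U^{9/8}$. Integrate the last inequality over $[s,t]$ and over $[s,t+\tau]$, using \eqref{window}. This gives
\[
W(t)+\int_t^{t+\tau}\iint\tilde\zeta\EE\lesssim U^{9/8}+U^{5/4}+U^2 .
\]
Since $\tilde\zeta=1$ on $\BB_{\mu-4\delta}$, the lemma follows.
\end{proof}

\subsubsection{Iteration}

\begin{proof}[Proof of Theorem~\ref{thm:main} in the harmonic case]
Let $\mu_*=\min(m_0,1,\tau)$. Given $t_0$, define
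\[
\mu_j=\tfrac12(1+2^{-j})\mu_*,\qquad \delta_j=2^{-j-4}\mu_*,\qquad t_{j+1}=t_j+\delta_j,\qquad U_j=U(\mu_j,t_j).
\]
Then $\mu_{j+1}=\mu_j-4\delta_j$. By Lemma~\ref{lem:iter}, there is $K\geq2$, independent of $t_0$, such that
\[
U_{j+1}\leq K^{j+1}U_j^{9/8}\qquad\text{whenever }U_j\leq1 .
\]
By \eqref{evap}, we have $U_0\leq(1+\Lambda^{-1})E(t_0)$. Lemma~\ref{lem:decay} allows us to fix $t_0$ so large that $U_0\leq K^{-72}$. By induction, $U_j\leq K^{-8j}U_0$ for all $j$.

The times $t_j$ increase to a finite limit $t_\infty$. For every $j$,
\[
\int_{\BB_{\mu_*/2}(t_\infty)}\int F(t_\infty)H\ud v\ud x\leq U_j ,
\]
so this integral vanishes. But $\BB_{\mu_*/2}(t_\infty)$ contains mass $\mu_*/2>0$, and $H>0$ almost everywhere. This contradiction shows that $T_*<\infty$. The blow-up follows from Lemma~\ref{lem:local}.
\end{proof}

\section{Blow-Up under Gravity}\label{sec:gravity}

For $x\in\R$ and $\Phi=g_0|x|$, the flow is explicit on each half-line. It is defined almost everywhere, and it preserves $H$ and the Lebesgue measure. The set $\OO$ is bounded.

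Lemmas~\ref{lem:local} and~\ref{lem:budget} therefore hold with the same proofs. The balance law \eqref{balance} holds for $\psi=1,v_1,H$. The invariance under $(x,v_1)\mapsto(-x,-v_1)$ is preserved, by uniqueness.

\begin{proof}[Proof of Theorem~\ref{thm:gravity}]
Put
\[
j=\int Fv_1\ud v,\qquad \MM(t,x)=\int_0^x\rho\ud y,\qquad n(t,x)=\int_0^x\int\EE\ud v\ud y .
\]
These three functions are odd in $x$. The mass balance therefore gives $\partial_t\MM=-j-n$, and so $\MM$ is locally Lipschitz. Taking $\zeta=\MM$ and $\psi=v_1$ in \eqref{balance}, we obtain
\[
\ddt\int\MM j\ud x=\int\Big(\rho\int Fv_1^2\ud v-j^2\Big)\ud x-g_0\int|\MM|\rho\ud x-\int nj\ud x-\iint\MM\EE v_1 .
\]
The first integrand on the right is at most $\rho P$. Next,
\[
\int|\MM|\rho\ud x=\frac{M(t)^2}4\geq\frac{m_0^2}4 .
\]
The last two terms are bounded by $C\iint\EE$, and $|\int\MM j\ud x|\leq C$. Integrating in time and using Lemma~\ref{lem:budget}, we find
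\[
\frac{g_0m_0^2}4\,T\leq C+\int_0^T\int\rho P\leq C+\eps T+C_\eps\qquad\text{for all }T<T_* .
\]
Taking $\eps=g_0m_0^2/8$ bounds $T_*$. The blow-up follows from Lemma~\ref{lem:local}.
\end{proof}

\phantomsection
\addcontentsline{toc}{section}{References}

\begin{thebibliography}{99}

\bibitem{Anderson}
{\sc M.~H. Anderson, J.~R. Ensher, M.~R. Matthews, C.~E. Wieman, and E.~A. Cornell}, {\em Observation of Bose--Einstein condensation in a dilute atomic vapor}, Science, 269 (1995), pp.~198--201.

\bibitem{AN}
{\sc L.~Arkeryd and A.~Nouri}, {\em On the Cauchy problem with large data for a space-dependent Boltzmann--Nordheim boson equation}, Commun. Math. Sci., 15 (2017), pp.~1247--1264.

\bibitem{APT}
{\sc A.~Arnold, M.~Pirner, and G.~Toshpulatov}, {\em Long time behavior of Fokker--Planck equations for bosons and fermions}, arXiv:2601.17594 (2026).

\bibitem{Bony}
{\sc J.-M. Bony}, {\em Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace}, Journ\'ees \'Equations aux D\'eriv\'ees Partielles (1987), Exp.~XVI.

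\bibitem{BE}
{\sc M.~Briant and A.~Einav}, {\em On the Cauchy problem for the homogeneous Boltzmann--Nordheim equation for bosons: local existence, uniqueness and creation of moments}, J. Stat. Phys., 163 (2016), pp.~1108--1156.

\bibitem{CL}
{\sc S.~Cai and X.~Lu}, {\em The spatially homogeneous Boltzmann equation for Bose--Einstein particles: rate of strong convergence to equilibrium}, J. Stat. Phys., 175 (2019), pp.~289--350.

\bibitem{Carleman}
{\sc T.~Carleman}, {\em Sur la th\'eorie de l'\'equation int\'egrodiff\'erentielle de Boltzmann}, Acta Math., 60 (1933), pp.~91--146.

\bibitem{Cercignani}
{\sc C.~Cercignani}, {\em Global weak solutions of the Boltzmann equation}, J. Stat. Phys., 118 (2005), pp.~333--342.

\bibitem{DG}
{\sc E.~De~Giorgi}, {\em Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari}, Mem. Accad. Sci. Torino Cl. Sci. Fis. Mat. Nat. (3), 3 (1957), pp.~25--43.

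\bibitem{EV14}
{\sc M.~Escobedo and J.~J.~L. Vel\'azquez}, {\em On the blow up and condensation of supercritical solutions of the Nordheim equation for bosons}, Comm. Math. Phys., 330 (2014), pp.~331--365.

\bibitem{EV15}
{\sc M.~Escobedo and J.~J.~L. Vel\'azquez}, {\em Finite time blow-up and condensation for the bosonic Nordheim equation}, Invent. Math., 200 (2015), pp.~761--847.

\bibitem{Hess}
{\sc H.~F. Hess}, {\em Evaporative cooling of magnetically trapped and compressed spin-polarized hydrogen}, Phys. Rev. B, 34 (1986), pp.~3476--3479.

\bibitem{HWC}
{\sc M.~Holland, J.~Williams, and J.~Cooper}, {\em Bose--Einstein condensation: kinetic evolution obtained from simulated trajectories}, Phys. Rev. A, 55 (1997), pp.~3670--3677.

\bibitem{KvD}
{\sc W.~Ketterle and N.~J. van Druten}, {\em Evaporative cooling of trapped atoms}, Adv. At. Mol. Opt. Phys., 37 (1996), pp.~181--236.

\bibitem{LiLu}
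{\sc W.~Li and X.~Lu}, {\em Global existence of solutions of the Boltzmann equation for Bose--Einstein particles with anisotropic initial data}, J. Funct. Anal., 276 (2019), pp.~231--283.

\bibitem{LP}
{\sc P.-L. Lions and B.~Perthame}, {\em Lemmes de moments, de moyenne et de dispersion}, C. R. Acad. Sci. Paris S\'er. I Math., 314 (1992), pp.~801--806.

\bibitem{Lu13}
{\sc X.~Lu}, {\em The Boltzmann equation for Bose--Einstein particles: condensation in finite time}, J. Stat. Phys., 150 (2013), pp.~1138--1176.

\bibitem{Lu14}
{\sc X.~Lu}, {\em The Boltzmann equation for Bose--Einstein particles: regularity and condensation}, J. Stat. Phys., 156 (2014), pp.~493--545.

\bibitem{LRW}
{\sc O.~J. Luiten, M.~W. Reynolds, and J.~T.~M. Walraven}, {\em Kinetic theory of the evaporative cooling of a trapped gas}, Phys. Rev. A, 53 (1996), pp.~381--389.

\bibitem{LuoLiu}
{\sc S.~Luo and J.-G. Liu}, {\em Bose--Einstein condensation without an initial low-energy concentration assumption}, arXiv:2609.01436 (2026).

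\bibitem{Morawetz}
{\sc C.~S. Morawetz}, {\em Time decay for the nonlinear Klein--Gordon equation}, Proc. Roy. Soc. London Ser. A, 306 (1968), pp.~291--296.

\bibitem{Nordheim}
{\sc L.~W. Nordheim}, {\em On the kinetic method in the new statistics and its application in the electron theory of conductivity}, Proc. Roy. Soc. London Ser. A, 119 (1928), pp.~689--698.

\bibitem{OW}
{\sc Z.~Ouyang and L.~Wu}, {\em On the quantum Boltzmann equation near Maxwellian and vacuum}, arXiv:2102.00657 (2021).

\bibitem{PW}
{\sc A.~Pulvirenti and B.~Wennberg}, {\em A Maxwellian lower bound for solutions to the Boltzmann equation}, Comm. Math. Phys., 183 (1997), pp.~145--160.

\bibitem{UU}
{\sc E.~A. Uehling and G.~E. Uhlenbeck}, {\em Transport phenomena in Einstein--Bose and Fermi--Dirac gases. I}, Phys. Rev., 43 (1933), pp.~552--561.

\end{thebibliography}

\end{document}
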